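\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}

\title[Maximal amenable MASAs without free complement]{Maximal amenable MASAs without free complement \\ in the free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

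\begin{abstract}
We prove that if $M$ is a free group factor, or any free product of diffuse tracial von Neumann algebras, then $M$ contains maximal amenable MASAs $A_\alpha$, $\alpha>1$, none of which is freely complemented and no two of which are conjugate by an automorphism of $M$. This answers Popa's free complementation problem in the negative. In fact, every separable diffuse amenable algebra occurs as a maximal amenable subalgebra of $M$ with no free complement. In the opposite direction, we prove Popa's weak free complementation conjecture: every amenable subalgebra of $L\F_n$ is free from some Haar unitary of $L\F_n$.
\end{abstract}

\maketitle

\section{Introduction}

A von Neumann subalgebra $Q$ of a tracial von Neumann algebra $M$ is \emph{freely complemented} if $M=Q*P$ for some subalgebra $P$. Popa discovered in \cite{Po82} that a diffuse amenable subalgebra with this property is maximal amenable, the basic example being the generator MASA of the free group factor $L\F_n$. The MASAs of maximal cyclic subgroups of $\F_n$ \cite{Po82} and the radial MASA \cite{CFRW09} are maximal amenable as well.

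Arbitrary maximal amenable subalgebras $Q\subset L\F_n$ are now known to resemble the freely complemented ones closely. By the solution to the Peterson--Thom conjecture \cite{H20,BC22,BoCo23}, such a $Q$ contains every amenable subalgebra that it meets diffusely, and the $Q$-bimodule $L^2(L\F_n)\ominus L^2Q$ is coarse \cite{HJK25}. Popa's \emph{free complementation problem} asks whether $Q$ must in fact be freely complemented (see \cite[Section 5]{P18} and \cite{BP23}). His \emph{weak free complementation conjecture}, recorded in \cite{BDH24} and checked there on the known examples, predicts that at least some Haar unitary of $L\F_n$ is free from $Q$.

Looking for a counterexample to the first problem, Boutonnet and Popa considered in \cite{BP23} a free product $M=*_{j\in J}M_j$ with semicircular elements $s_j\in M_j$. They proved that the algebras $A(t)=\{\sum_j t_js_j\}''$, where $t\in\ell^2_\R(J)$ has at least two non-zero entries, are maximal amenable in $M$, and that two of them can be intertwined only if their weights are proportional.

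The proposed candidates have since all turned out to be freely complemented. Boschert, Davis and Hiatt \cite{BDH24} showed this for MASAs reassembled from corners of the generator MASAs. Shlyakhtenko treated the commutator MASA \cite{Sh26a}. Building on OpenAI's proof that the free group factors are isomorphic \cite{OAI26}, he then showed that the radial MASA and all maximal cyclic subgroup MASAs are images of the generator MASA under automorphisms \cite{Sh26b}. Finally, Grabowski and Wirth \cite{GW26} proved that each $A(t)$ has a free complement isomorphic to $M$, so that the whole family of \cite{BP23} lies in one orbit of $\Aut(M)$. As far as we know, it has remained possible that all maximal amenable MASAs of $L\F_n$ are conjugate by automorphisms.

In this note we show that the free complementation problem has a negative answer, in each of the factors considered in \cite{BP23}. We obtain a continuous family of maximal amenable MASAs which cannot be intertwined even after applying an automorphism.

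\begin{thm}\label{main}
Let $M$ be an interpolated free group factor $L\F_r$, $1<r\leq\infty$, or a free product $*_{j\in J}M_j$ of diffuse tracial von Neumann algebras, with $|J|\geq2$. Then $M$ contains maximal amenable MASAs $A_\alpha$, $1<\alpha<\infty$, such that:
\begin{enumerate}
\item[$(a)$] $A_\alpha$ is not freely complemented in $M$, nor is $A_\alpha p$ in $pMp$ for any non-zero projection $p\in A_\alpha$;
\item[$(b)$] $\theta(A_\alpha)\prec_M A_\beta$ for some $\theta\in\Aut(M)$ if and only if $\alpha=\beta$.
\end{enumerate}
\end{thm}

Here $\prec_M$ is Popa's intertwining relation. For MASAs $A,B$ in a II$_1$ factor $M$, one has $A\prec_MB$ iff there is a non-zero partial isometry $v\in M$ with $v^*v\in A$, $vv^*\in B$ and $vAv^*=Bvv^*$ (Theorem A.1 in \cite{P01}). This is the only form in which we use it. Subalgebras are unital and embeddings preserve the trace.

Our next two results show that no assumption on the isomorphism type of $Q$ restores free complementation, but that the weak conjecture is true.

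\begin{thm}\label{alltypes}
Let $M$ be as in Theorem \ref{main} and let $Q$ be a diffuse amenable tracial von Neumann algebra with separable predual. Then $Q$ embeds as a maximal amenable subalgebra of $M$ which is not freely complemented in $M$, nor in any tracial von Neumann algebra containing $M$.
\end{thm}

\begin{thm}\label{weak}
For every amenable von Neumann subalgebra $Q\subset L\F_n$, $2\leq n\leq\infty$, there is a Haar unitary in $L\F_n$ that is free from $Q$.
\end{thm}

The obstruction behind the first two theorems is the following. If $M=Q*P$, then the algebras $D*P$, with $D\subset Q$ finite dimensional, approximate $M$, and each of them is orthogonal to $Q\ominus D$. We construct $Q\subset M$ so that any subalgebra which almost contains a certain fixed finite set, and contains a suitable $D$, must almost contain new elements of $Q$. Near containment is passed along an infinite chain of finite Heisenberg groups, with summable losses. Counting the new elements gives a numerical invariant, equal to $\alpha$ for $A_\alpha$.

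The estimate we need for Heisenberg groups is an angle computation of the kind used by Ershov and Jaikin-Zapirain \cite{EJ10} to prove property (T). As in \cite{BP23}, maximal amenability comes from the absorption theorem of \cite{BH16}, and we identify the ambient factor by Dykema's methods \cite{Dy93,DR11}. Theorem \ref{weak} is proved last, by an independent argument using free Brownian motion and random matrices.

Recent preprints are used in exactly two reductions. For Theorem \ref{weak} we treat $n=\infty$, and the other cases follow from $L\F_n\simeq L\F_\infty$ \cite{OAI26,Sh26b}. For Theorems \ref{main} and \ref{alltypes} we treat
\begin{equation}\label{form}
M=N*L\F_r,\qquad 1<r<\infty,
\end{equation}
where $N$ is any tracial von Neumann algebra, possibly $\C$. This covers all interpolated free group factors directly. A general free product can be written as $M=M_1*M_2$ with $M_1,M_2$ diffuse. By \cite[Theorem 1.4]{GW26}, one then has $M=\{s_1+s_2\}''*v_1M_1v_1^**v_2M_2v_2^*$ for standard semicircular elements $s_i\in M_i$ and some unitaries $v_i$. Thus $M\simeq M*L\mathbb Z\simeq M*L\F_2$, which is of the form \eqref{form} (see also Remark \ref{final}.$2^\circ$).

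\medskip

We begin with the finite groups. Let $W,K$ be finite vector spaces over the field $\Bbbk$ with $q$ elements, where $q$ is a power of $2$. Let $V$ be a quotient of the additive group $W\otimes_\Bbbk K$ and let $b:W\times K\to V$ be the induced biadditive map. The associated \emph{Heisenberg group} is $H=(K\times V)\rtimes W$, where $w\cdot(k,v)=(k,v+b(w,k))$. The subgroup $V$ is central in $H$ and is generated by the commutators $b(w,k)$. Given a unitary representation and a finite subgroup $S$, we write $p_S$ for the projection onto the $S$-invariant vectors.

\begin{lem}\label{heis}
If $\xi$ is a $K$-invariant vector in a unitary representation of $H$, then
\[\|\xi-p_H\xi\|^2\leq(1-q^{-1})^{-1}\|\xi-p_W\xi\|^2.\]
\end{lem}

\begin{proof}
We may assume that $V$ acts by a character $\chi$. If $\chi$ is trivial, then the actions of $W$ and $K$ commute and $p_W\xi=p_H\xi$. Suppose that $\chi$ is non-trivial, so that $p_H=0$. For $w\in W$ and $k\in K$ we have
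\[\langle w\xi,\xi\rangle=\langle kwk^{-1}\xi,\xi\rangle=\chi(b(w,k))\langle w\xi,\xi\rangle.\]
Thus $\langle w\xi,\xi\rangle=0$ unless $w$ lies in $W^\chi=\{w\mid\chi(b(w,k))=1,\ \forall k\in K\}$. This is a $\Bbbk$-subspace, because $b(\lambda w,k)=b(w,\lambda k)$, and it is proper, because the values of $b$ generate $V$. So its index is at least $q$, and
$\|p_W\xi\|^2=|W|^{-1}\sum_w\langle w\xi,\xi\rangle\leq q^{-1}\|\xi\|^2$.
\end{proof}

Fix $\alpha>1$ and a large constant $c_0$. For $n\geq1$, let $\Bbbk_n$ be the field with $q_n=2^{r_n}$ elements, where $r_n=\lceil2\log_2(n+2)\rceil$. For $n\geq0$, let $d_n$ be the least multiple of $r_{n+1}$ that is at least $c_0(n+1)^{\alpha-1}$. Then $d_n\asymp n^{\alpha-1}$, so there is an integer $\ell$ with $2d_n\leq\ell d_{n-1}$ for all $n\geq1$. Let $W_n$ be a $\Bbbk_{n+1}$-vector space with $2^{d_n}$ elements, and for $n\geq1$ put
\[K_n=\Bbbk_n^{\,\ell},\qquad Z_n=(\mathbb Z/2\mathbb Z)^{d_n}.\]
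By the choice of $\ell$, the group $V_n=Z_n\times W_n$ is a quotient of $W_{n-1}\otimes_{\Bbbk_n}K_n$. We obtain Heisenberg groups
\[H_n=(K_n\times Z_n\times W_n)\rtimes W_{n-1},\qquad n\geq1.\]
Since $\sum_nq_n^{-1}<1/2$, these data satisfy
\begin{equation}\label{sizes}
\prod_{n\geq1}(1-q_n^{-1})\geq\frac12,\qquad\sum_{j\leq n}\log|K_j|=O(n\log n),\qquad\sum_{j\leq n}\log|Z_j|\asymp n^\alpha.
\end{equation}

Now let $Q$ be a tracial von Neumann algebra generated by finite dimensional subalgebras $\C=Q_0\subset Q_1\subset\cdots$, where each inclusion extends to an embedding
\begin{equation}\label{Qn}
Q_{n-1}\otimes L(K_n\times Z_n)\subset Q_n.
\end{equation}
If equality holds for all $n$, then $Q=L(\bigoplus_nK_n\times Z_n)$, and this will be our algebra $A_\alpha$.

Every $Q$ as in Theorem \ref{alltypes} has such subalgebras. Indeed, by \cite{Co76}, $Q$ is a finite or countable direct sum of algebras $Qz_i=F_i\otimes S_i^{\otimes\infty}$, where $F_i$ is a matrix algebra and $S_i$ is one of $\C^2$, $\mathbb M_2$, $\mathbb M_2\otimes\C^2$, with the uniform trace. Let $\sigma_j\in Q$ be given in each summand by a trace zero symmetry in the $j$'th copy of $S_i$, and define $j_n$ by $2^{j_n}=\prod_{j\leq n}|K_j||Z_j|$. Then one can take
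\[Q_n=\bigoplus_{i\leq n}\big(F_i\otimes S_i^{\otimes j_n}\big)\ \oplus\ \{\sigma_1,\dots,\sigma_{j_n}\}''\Big(1-\sum_{i\leq n}z_i\Big),\]
with $L(K_n\times Z_n)$ generated by the $\sigma_j$, $j_{n-1}<j\leq j_n$.

Given \eqref{Qn}, we put
\[C_n=Q_n\otimes LW_n,\qquad C_n^0=Q_{n-1}\otimes L(K_n\times Z_n\times W_n),\qquad B_n=(Q_{n-1}\otimes LH_n)*_{C_n^0}C_n.\]
When $Q=A_\alpha$, this is simply $B_n=Q_{n-1}\otimes LH_n$. The algebra $B_n$ contains $C_n$, and it contains $C_{n-1}$ through the inclusion $W_{n-1}\subset H_n$. Since $W_{n-1}$ meets $K_n\times Z_n\times W_n$ trivially, we have
\begin{equation}\label{square}
E_{C_n}(x)=E_{C_n^0}(x)=E_{Q_{n-1}}(x),\qquad x\in C_{n-1}.
\end{equation}
For $1<\rho<\infty$, embed $C_0=LW_0$ in $L\F_\rho$ and define
\[M_0=N*L\F_\rho,\qquad M_n=M_{n-1}*_{C_{n-1}}B_n,\qquad M=\Big(\bigcup_nM_n\Big)''.\]
From now on $M_n$ denotes these algebras. The embeddings $Q_n\subset C_n\subset M$ are compatible, and so they give an embedding $Q\subset M$. We first check that this $M$ is the required factor.

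\begin{lem}\label{ident}
Given $1<r<\infty$, one can choose $c_0$ and $\rho$ so that $M\simeq N*L\F_r$.
\end{lem}

\begin{proof}
By associativity of free products we may assume $N=\C$. We use the compression formula $(L\F_\rho)^\lambda=L\F_{1+(\rho-1)/\lambda^2}$ and the following facts on \emph{standard embeddings} of interpolated free group factors, from \cite[Section 4]{Dy93}. The inclusions $L\F_\rho\subset L\F_\rho*L\mathbb Z=L\F_{\rho+1}$ and $L\F_\rho\subset L\F_\rho*\C^2=L\F_{\rho+2a(1-a)}$ are standard, where $a,1-a$ are the weights of $\C^2$. An inclusion is standard iff its compression by a non-zero projection of the smaller factor is. The inductive limit of standard embeddings $L\F_{\rho_1}\subset L\F_{\rho_2}\subset\cdots$ is $L\F_{\lim\rho_i}$.

For a finite dimensional algebra $C$, put $\delta(C)=\sum\tau(e)^2$, with one minimal projection $e$ taken from each simple summand. We claim that if $C\subset P=L\F_\rho$ and $C\subsetneq B$ with $B$ finite dimensional, then $P\subset\tilde P=P*_CB$ is a standard embedding into $L\F_{\rho+\delta(C)-\delta(B)}$. As in \cite{DR11}, we pass from $C$ to $B$ by first adjoining a MASA of $C'\cap B$, one projection at a time, and then adjoining the missing matrix units. This leaves two cases.

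In the first case, $B$ is generated by $C$ and $eBe=\C^2$, for a minimal projection $e\in C$. The centered elements of $ePe$ and of $eBe$ are orthogonal to $C$, so $e\tilde Pe=ePe*\C^2$.

In the second case, $B$ is generated by $C$ and a partial isometry $v$ whose supports $e=v^*v$, $f=vv^*$ are minimal projections in distinct summands of $C$. Take $w\in P$ with the same supports. Then $e\tilde Pe$ is generated by $ePe$ and the unitary $w^*v$. The element $v$, the spaces $ePf$, $fPe$, and the centered elements of $ePe$, $fPf$ are all orthogonal to $C$. Hence $w^*v$ is a Haar unitary free from $ePe$, and $e\tilde Pe=ePe*L\mathbb Z$. In both cases the claim follows by amplification.

Applying the claim successively to $C_{n-1}\subset Q_{n-1}\otimes LH_n$ and $C_n^0\subset C_n$, we get $M\simeq L\F_{\rho+\kappa}$, where $\kappa$ does not depend on $\rho$ and
\[0\leq\kappa\leq\sum_{n\geq1}\big(\delta(C_{n-1})+\delta(C_n^0)\big)\leq2\sum_{n\geq0}2^{-d_n}.\]
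For large $c_0$ we have $\kappa<r-1$, and we take $\rho=r-\kappa$.
\end{proof}

Let $M_{>n}$ be the von Neumann algebra generated by the $B_j$, $j>n$. It contains $Q$, and by associativity we have $M=M_n*_{C_n}M_{>n}$.

\begin{lem}\label{maxam}
For $x\in M_n$ we have
\begin{equation}\label{expect}
E_{M_{>n+1}}(x)=E_{C_{n+1}}(x)=E_{Q_n}(x)=E_Q(x).
\end{equation}
Moreover, $Q$ is maximal amenable in $M$.
\end{lem}

\begin{proof}
The first equality holds by freeness over $C_{n+1}$. Freeness over $C_n$ gives $E_{B_{n+1}}(x)=E_{C_n}(x)$, so the second one follows from \eqref{square}. The third one then follows from $Q_n\subset Q\subset M_{>n+1}$. By \eqref{expect}, an element of $\bigcap_nM_{>n}$ that is orthogonal to $Q$ is orthogonal to every $M_n$. Thus $\bigcap_nM_{>n}=Q$.

The main theorem of \cite{BH16} implies that in a tracial amalgamated free product $P_1*_CP_2$ with $C$ finite dimensional, an amenable subalgebra having diffuse intersection with $P_2$ is contained in $P_2$. As $Q$ is diffuse, any amenable algebra containing $Q$ lies in each $M_{>n}$, and hence equals $Q$.
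\end{proof}

We view the $H_n$ as subgroups of $\cU(M)$. By construction, the copies of $W_n$ in $H_n$ and $H_{n+1}$ coincide, $K_nZ_n\subset Q_n$, and $H_n$ commutes with $Q_{n-1}$. Let $G_m$ be the group generated by the $H_j$, $j>m$. The point of the next lemma is that its constant does not depend on $n$.

\begin{lem}\label{chain}
Let $0\leq m<n$ and let $\varphi$ be a positive definite function on $G_m$ with $\varphi(1)\leq1$. If $\re\varphi\geq1-\eta$ on $W_m$ and on $K_{m+1}\cdots K_n$, then $\re\varphi\geq1-33\eta$ on $Z_{m+1}\cdots Z_n$.
\end{lem}

\begin{proof}
Write $\varphi(g)=\langle g\zeta,\zeta\rangle$. If $S$ is one of the two finite groups in the hypothesis, then averaging over $S$ gives $\|p_S\zeta\|^2\geq1-\eta$, so $\|\zeta-p_S\zeta\|^2\leq\eta$. Thus the vector $\xi=p_{K_{m+1}\cdots K_n}\zeta$ satisfies $\|\zeta-\xi\|\leq\sqrt\eta$ and $\|\xi-p_{W_m}\xi\|\leq2\sqrt\eta$.

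For $m\leq j\leq n$, put $S_j=Z_{m+1}\cdots Z_j$, with $S_m$ trivial, and $\xi_j=p_{S_jW_j}\xi$. Let $j>m$. Since $S_{j-1}$ commutes with $H_j$, the vector $\xi'=p_{S_{j-1}}\xi$ is $K_j$-invariant, and $p_{H_j}\xi'$ is invariant under $S_{j-1}H_j\supset S_jW_j$. By Lemma \ref{heis},
\begin{align*}
\|\xi-\xi_j\|^2&\leq\|\xi-p_{H_j}\xi'\|^2=\|\xi-\xi'\|^2+\|\xi'-p_{H_j}\xi'\|^2\\
&\leq(1-q_j^{-1})^{-1}\big(\|\xi-\xi'\|^2+\|\xi'-p_{W_{j-1}}\xi'\|^2\big)=(1-q_j^{-1})^{-1}\|\xi-\xi_{j-1}\|^2.
\end{align*}
By \eqref{sizes} we get $\|\xi-\xi_n\|^2\leq8\eta$, and so $\|\zeta-\xi_n\|\leq4\sqrt\eta$. Any $z\in S_n$ fixes $\xi_n$, whence
$\re\varphi(z)=\|\zeta\|^2-\frac12\|z\zeta-\zeta\|^2\geq1-\eta-32\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alltypes}]
In view of Lemmas \ref{ident} and \ref{maxam}, we only have to rule out an inclusion $M\subset Q*P$ that is the identity on $Q$. Assume there is one. Put $D_n=Q_{n-1}\otimes LK_n\subset Q$ and consider the positive definite functions $\varphi_n(g)=\tau(E_{D_n*P}(g)g^*)$ on $G_0$. We have $\varphi_n=1$ on $K_1\cdots K_n$. Since $D_n*P\nearrow Q*P$, we also have $\varphi_n\to1$ on the finite set $W_0$. By Lemma \ref{chain}, $\re\varphi_n\geq1/2$ on $Z_n$ for large $n$. But $E_{D_n*P}(z)=E_{D_n}(z)=0$ for every non-trivial $z\in Z_n$, a contradiction.
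\end{proof}

To tell the algebras $A_\alpha$ apart, we make this argument quantitative.

\begin{defn*}
Let $A$ be an abelian subalgebra of a tracial von Neumann algebra $M$. We denote by $\gamma(A\subset M)\in[1,\infty]$ the infimum of the numbers $\gamma\geq1$ with the following property. For every finite $F\subset M$ and $\eps>0$ there is $c>0$ such that, for every finite dimensional subalgebra $D\subset A$, some normal completely positive map $\Phi:M\to M$, with $\Phi(1)\leq1$ and $\tau\circ\Phi\leq\tau$, satisfies
\[\sup_{x\in F\cup(D)_1}\|\Phi(x)-x\|_2\leq\eps,\qquad\dim\Phi(A)\leq\exp\big(c(1+\log\dim D)^\gamma\big).\]
\end{defn*}

Here $(D)_1$ is the unit ball of $D$. The number $\gamma(A\subset M)$ depends only on the isomorphism class of the inclusion. If $M=A*P$, then it equals $1$. Indeed, choose a finite dimensional $D_0\subset A$ such that $F$ lies within $\eps$ of $D_0*P$. Then $\Phi=E_{(D\vee D_0)*P}$ maps $A$ onto $D\vee D_0$.

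\begin{lem}\label{gamma}
For every non-zero projection $p\in A_\alpha$ we have $\gamma(A_\alpha p\subset pMp)=\alpha$.
\end{lem}

\begin{proof}
Write $A=A_\alpha$ and $E_n=E_{Q_n}$. We start with the upper bound. We may assume $p=1$, because for $D\subset Ap$ one can compress by $p$ the map $\Phi$ associated with $D\oplus\C(1-p)$.

Given $F$ and $\eps$, choose $m$ such that $F$ lies within $\eps$ of $M_m$, and put $\eta=\eps^4/8$. Let $p_1,\dots,p_d$ be the minimal projections of $D\subset A$. The conditional entropies
\[h_n=-\sum_i\tau\big(E_n(p_i)\log E_n(p_i)\big)\]
decrease with $n$ and lie in $[0,\log d]$. So there is $n$ with $m\leq n\leq m+1+\eta^{-1}\log d$ and $h_n-h_{n+1}\leq\eta$. This difference is the relative entropy of $(E_{n+1}(p_i))_i$ with respect to $(E_n(p_i))_i$, and Pinsker's inequality gives
\[\sum_i\|E_{n+1}(p_i)-E_n(p_i)\|_1\leq\sqrt{2\eta}=\eps^2/2.\]
We now turn approximate independence into exact independence, as is customary in Ornstein theory. Under each minimal projection $e$ of $Q_{n+1}$, transfer mass between the projections $p_ie$ until they have traces $\tau(E_n(p_i)e)$. This is possible because $Ae$ is diffuse. We get a partition of unity $(\tilde p_i)_i$ in $A$ with $E_{n+1}(\tilde p_i)=E_n(p_i)$ and $\sum_i\|p_i-\tilde p_i\|_1\leq\eps^2/2$. Let $\tilde D$ be generated by $Q_n$ and the $\tilde p_i$. Then $(D)_1$ lies within $\eps$ of $\tilde D$ in $\|\cdot\|_2$, and $E_{n+1}(\tilde D)=Q_n$.

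By \eqref{expect} we have $E_A(C_{n+1})=Q_{n+1}$, so $\tilde D\ominus Q_n\subset M_{>n+1}\ominus C_{n+1}$. Also by \eqref{expect}, $M_n\ominus Q_n\subset M_{n+1}\ominus C_{n+1}$. The algebra $P=M_n\vee\tilde D$ is densely spanned by $\tilde D$ and by the alternating words in $M_n\ominus Q_n$ and $\tilde D\ominus Q_n$ having at least one letter from $M_n\ominus Q_n$. These words are reduced in $M_{n+1}*_{C_{n+1}}M_{>n+1}$, and they are orthogonal to $M_{>n+1}\supset A$. Hence $E_P(A)=\tilde D$. The map $\Phi=E_P$ moves the elements of $F\cup(D)_1$ by at most $\eps$, and \eqref{sizes} gives
\[\log\dim\Phi(A)\leq\log d+\log\dim Q_n\leq c(1+\log d)^\alpha,\]
with $c$ independent of $D$. So $\gamma(A\subset M)\leq\alpha$.

For the lower bound, put $\delta=1/300$. Since $E_m(p)\to p$, there are $m$ and a minimal projection $e\in Q_m$ such that $f=ep$ satisfies $\|e-f\|_2\leq\delta\|e\|_2$. Note that $e$ commutes with $G_m$. We test the definition for $Ap\subset pMp$ on
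\[F=\{fwf\mid w\in W_m\},\qquad\eps=\delta\|e\|_2,\qquad D=L(K_{m+1}\cdots K_n)f\oplus\C(p-f),\]
where $n>m$ is arbitrary. Let $\Phi:pMp\to pMp$ be a subunital, subtracial, completely positive map moving $F\cup(D)_1$ by at most $\eps$. Then $\Psi(x)=\Phi(fxf)$ defines a completely positive $\|\cdot\|_2$-contraction on $M$, and
\[\varphi(g)=\tau(e)^{-1}\tau\big(\Psi(eg)(eg)^*\big)\]
is a positive definite function on $G_m$ with $\varphi(1)\leq1$. For $g$ in $W_m$ or in $K_{m+1}\cdots K_n$ we have
\[\|\Psi(eg)-eg\|_2\leq\|\Phi(fgf)-fgf\|_2+\|fgf-ege\|_2\leq3\delta\|e\|_2,\]
so that $\re\varphi(g)\geq1-1/100$. By Lemma \ref{chain}, $\re\varphi\geq1/2$ on $Z=Z_{m+1}\cdots Z_n$.

The vectors $ez/\|e\|_2$, $z\in Z$, are orthonormal in $L^2A$. The compression of $\Psi$ to their span is a contraction of rank at most $\dim\Phi(Ap)$, and its trace is $\sum_z\varphi(z)$. Therefore $\dim\Phi(Ap)\geq|Z|/2$. By \eqref{sizes}, any admissible exponent $\gamma$ satisfies $n^\alpha=O((n\log n)^\gamma)$ as $n\to\infty$, so $\gamma\geq\alpha$.
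\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{ident}, all the $A_\alpha$ can be realized in the same factor \eqref{form}. They are abelian and maximal amenable by Lemma \ref{maxam}, and thus they are MASAs. Since freely complemented algebras have $\gamma=1$, Lemma \ref{gamma} gives $(a)$. If $\theta(A_\alpha)\prec_MA_\beta$, then the inclusions $A_\alpha p\subset pMp$ and $A_\beta p'\subset p'Mp'$ are isomorphic for some non-zero projections $p\in A_\alpha$, $p'\in A_\beta$. So $\alpha=\beta$ by Lemma \ref{gamma}. The converse in $(b)$ is trivial.
\end{proof}

\medskip

We turn to Theorem \ref{weak}, for which we change notation. Let $x(\eta)$, $\eta\in\ell^2_\R(\mathbb N)\otimes L^2_\R[0,1]$, be the semicircular elements given by the free Gaussian functor, and let $\tilde M$ be the factor they generate. The processes $x_j(s)=x(e_j\otimes1_{[0,s]})$ are free Brownian motions. We realize $L\F_\infty$ as the algebra $M=\{x_j(1)\mid j\geq1\}''$ of their endpoints, fix an amenable $Q\subset M$, and put
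\[P_{n,T}=Q\vee\{x_j(s)\mid j\leq n,\ s\leq T\}'',\qquad0<T<1.\]
The plan is to find Haar unitaries in these algebras that are exactly free from $Q$, and to move them step by step into $M$.

Put $v_j(s)=(x_j(1)-x_j(s))/(1-s)$. For $s<s+h<1$ we have
\begin{equation}\label{bridge}
x_j(s+h)-x_j(s)=hv_j(s)+x\Big(e_j\otimes\big(1_{[s,s+h]}-\tfrac h{1-s}1_{[s,1]}\big)\Big).
\end{equation}
The last term has variance $h-h^2/(1-s)$. It is free from the algebra generated by $M$, by the $x_j(s')$ with $s'\leq s$, and by the processes $x_i$ with $i\neq j$.

Amenability is used only in the next lemma, which says that $Q$ is of little help in predicting most of the $x_j$. As in \cite{V94}, the reason is that the matrix models of a finite dimensional algebra can be taken in one unitary orbit. We exploit this through the covering bound for mutual information from \cite{YB99}.

\begin{lem}\label{info}
Let $T<1$, $h=(1-T)/2$ and $t_1,\dots,t_n\in[0,T]$. If $P=Q\vee\{x_j(s)\mid j\leq n,\ s\leq t_j\}''$, then
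\[\sum_{j\leq n}\|E_P(v_j(t_j))\|_2^2\leq2h^{-1}\log(9n)+4h^{-2}.\]
\end{lem}

\begin{proof}
Put $\Delta_j=x_j(t_j+h)-x_j(t_j)$, so that $E_P(\Delta_j)=hE_P(v_j(t_j))$ by \eqref{bridge}. Let $D\subset Q$ be finite dimensional, and let $f_1,\dots,f_n$ be self-adjoint polynomials, with coefficients in $D$, in the $x_i(s)$, $i\leq n$, $s\leq t_i$. We will prove that
\begin{equation}\label{dual}
\sum_{j\leq n}\Big(\tau(f_j\Delta_j)-\frac h2\tau(f_j^2)\Big)\leq\log(9n)+\frac2h.
\end{equation}
Since $Q$ is hyperfinite \cite{Co76}, we can then let $f_j\to E_P(v_j(t_j))$ in $\|\cdot\|_2$, and the lemma follows.

We first set up a matrix model. Along a sequence $N\to\infty$, fix unital $*$-homomorphisms $\rho_N:D\to\mathbb M_N$ with $\tr\circ\rho_N\to\tau$, where $\tr$ is the normalized trace. Let $G_1,G_2,\dots$ be independent $N\times N$ GUE matrices with $\E\tr(G_j^2)=1$. Almost surely, they define an embedding of $M$ into every ultraproduct of the $\mathbb M_N$, and its restriction to $D$ is unitarily conjugate to $(\rho_N)_N$. Hence there are random unitaries $U_0$ such that $(U_0\rho_N(\cdot)U_0^*,G_1,\dots,G_n)$ converges in moments to $(D,x_1(1),\dots,x_n(1))$, almost surely.

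Let $U_1$ be an independent Haar distributed unitary matrix, and put $U=U_1U_0$ and $G_j^0=U_0^*G_jU_0$. Then $U$ is independent of $G^0=(G^0_j)_{j\leq n}$, while the matrices $UG_j^0U^*=U_1G_jU_1^*$ are still independent GUE. Give the Hermitian matrices the inner product $N^2\tr(ab)$, and take standard Brownian bridges $\beta_j$ in this Euclidean space, independent of each other and of all the above. Then
\[X_j(s)=sUG_j^0U^*+\beta_j(s),\qquad j\leq n,\]
are independent standard Brownian motions. By asymptotic freeness \cite{V91} and the uniform moment bounds for the norms of GUE matrices, the expected moments of $(U\rho_N(\cdot)U^*,X_j(s))$ converge to the moments of $(D,x_j(s))$.

Let $I$ be the mutual information between $U$ and the path $(X(s))_{s\leq1-h}$. The process $X(s)-\frac s{1-h}X(1-h)$, $s\leq1-h$, is independent of $(U,X(1-h))$. So $I$ is also the mutual information between $U$ and $X(1-h)$. The law $\nu_u$ of $X(1-h)$ given $U=u$ is the mixture, over $G^0$, of the Gaussian laws with mean $(1-h)uG^0u^*$ and variance $h(1-h)$. By joint convexity of the relative entropy $\KL$,
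\[\KL(\nu_u\,|\,\nu_{u'})\leq\frac{N^2}{2h}\sum_{j\leq n}\E\|uG_j^0u^*-u'G_j^0u'^*\|_2^2\leq\frac{2nN^2}h\|u-u'\|^2.\]
By volume comparison, $\cU(N)$ has an $n^{-1/2}$-net $\mathcal V$ for the operator norm with $|\mathcal V|\leq(3\sqrt n)^{2N^2}$. Let $\bar\nu$ be the average of the $\nu_{u'}$, $u'\in\mathcal V$. Since $\bar\nu\geq|\mathcal V|^{-1}\nu_{u'}$ for each such $u'$, we get
\begin{equation}\label{MI}
I\leq\E\KL(\nu_U\,|\,\bar\nu)\leq\log|\mathcal V|+2N^2/h\leq N^2\big(\log(9n)+2/h\big).
\end{equation}

Finally, let $F_j$ be the value of $f_j$ in the matrix model, and put
\[\Lambda=N^2\sum_{j\leq n}\Big(\tr\big(F_j(X_j(t_j+h)-X_j(t_j))\big)-\frac h2\tr(F_j^2)\Big).\]
This is a function of $U$ and $(X(s))_{s\leq1-h}$. Under the product of their laws, the increments in $\Lambda$ are independent Gaussian vectors of variance $h$, jointly independent of $(F_j)_j$. So $e^\Lambda$ has integral $1$ for the product law, and the Gibbs variational inequality gives $\E\Lambda\leq I$ for the joint law. Dividing by $N^2$ and using \eqref{MI}, we obtain \eqref{dual} in the limit.
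\end{proof}

Subtracting from $x_j$ its predictable part produces a process that is exactly free from $Q$. This is the free analogue of the innovation process of filtering theory \cite{FKK72}. It rests on a free version of L\'evy's characterization of Brownian motion, as in \cite{BCG03}, which we prove in the form we need.

\begin{lem}\label{innov}
Let $0<T<1$, $n\geq0$, $k\geq1$, $\eps>0$, and put $P^0=Q\vee\{x_1(T),\dots,x_n(T)\}''$. There are arbitrarily large $m$ for which $P_{m+k,T}$ contains free Brownian motions $(y_i(s))_{s\leq T}$, $1\leq i\leq k$, mutually free and jointly free from $P^0$, with $\|y_i(T)-x_{m+i}(T)\|_2\leq\eps$.
\end{lem}

\begin{proof}
For $m\geq n$ and $s\leq T$, define
\[P^s=P^0\vee\{x_{m+i}(s')\mid i\leq k,\ s'\leq s\}'',\qquad a_i(s)=E_{P^s}(v_{m+i}(s)),\]
\[y_i(s)=x_{m+i}(s)-\int_0^sa_i(s')\,ds'\in P^s.\]
The $a_i(s)$ are uniformly bounded in norm and are $\|\cdot\|_2$-continuous in $s$ off a countable set, so the integral makes sense.

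Let $m$ run over the values $n+lk$, $R\leq l<2R$. Apply Lemma \ref{info} to the first $n+2Rk$ processes, with $t_j=T$ for $j\leq n$ and $t_j=s$ otherwise. It shows that the sum of $\sum_i\|a_i(s)\|_2^2$ over these $R$ values of $m$ is $O(\log R)$, uniformly in $s$. So for one of them $\sum_i\int_0^T\|a_i(s)\|_2^2\,ds=O(R^{-1}\log R)$, which gives the required estimate when $R$ is large.

It remains to find the distribution of $y=(y_i)_i$ over $P^0$. By \eqref{bridge}, we have $E_{P^s}(x_{m+i}(s+h)-x_{m+i}(s))=ha_i(s)$ and $E_{P^s}(a_i(s+h))=a_i(s)$. Therefore
\begin{equation}\label{levy}
E_{P^s}\big(y_i(s+h)-y_i(s)\big)=0,\qquad y_i(s+h)-y_i(s)=\sqrt h\,\sigma_i+O(h),
\end{equation}
where $(\sigma_i)_i$ is a standard free semicircular system, free from $P^s$, and the error is in operator norm, uniformly in $s$.

Let $y'$ be a free $k$-tuple of free Brownian motions, free from $\tilde M$. For $t\in[0,T]$ put
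\[y^t(s)=y(\min(s,t))+y'(\max(s,t))-y'(t),\]
so that $y^0=y'$ and $y^T=y$. Let $\phi(t)$ be the trace of a fixed monomial in elements of $P^0$ and in the $y_i^t(s)$, with $s$ in a finite set $S$. Suppose that $(t,t+h)$ does not meet $S$, and let $\mathcal P$ be generated by $P^t$ and the increments of $y'$ after time $t+h$. Then $\phi(t+h)$ and $\phi(t)$ are the traces of one polynomial, with uniformly bounded coefficients in $\mathcal P$, evaluated at $y(t+h)-y(t)$ and at $y'(t+h)-y'(t)$ respectively. Both increments satisfy \eqref{levy} with $\mathcal P$ in place of $P^s$. So the terms of degree $0$ agree, those of degree $1$ vanish, and the remaining ones agree up to $O(h^{3/2})$. Summing over finer and finer partitions containing $S$, we get $\phi(T)=\phi(0)$. Thus $y$ and $y'$ have the same distribution over $P^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $\mathcal X$ be the set of Haar unitaries that are free from $Q$ and lie in some $P_{n,T}$ with $T<1$. It is non-empty by Lemma \ref{innov}. Write $d(u)=\|u-E_M(u)\|_2$.

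\smallskip
{\bf Claim.} For $u\in\mathcal X$ and $\eps>0$, there is $u'\in\mathcal X$ with $d(u')\leq2\eps$ and $\|u'-u\|_2\leq2d(u)+4\eps$.
\smallskip

Say $u\in P_{n,T_0}$. Choose $\eta_1,\dots,\eta_k\in\R^n\otimes L^2_\R[0,T_0]$ and a polynomial $f$ with coefficients in $Q$ such that $z=f(x(\eta_1),\dots,x(\eta_k))$ satisfies $\|u-z\|_2\leq\eps$. For $T_0\leq T\leq1$, let $\eta^T$ denote the projection of a vector $\eta$ onto
\[\cK_T=\R^n\otimes\big(L^2_\R[0,T]\ominus\R1_{[0,T]}\big).\]
Since $T_0<1$, the map $\eta\mapsto\eta^1$ is injective on $\R^n\otimes L^2_\R[0,T_0]$. After a linear change of variables, we may thus assume that the $\eta_i^1$ are orthonormal. Then $x(\eta_i)=b_i+x(\eta_i^1)$, where $b_i=x(\eta_i-\eta_i^1)\in M$ and $(x(\eta_i^1))_i$ is a standard semicircular system free from $M$. Put
\[z_m=f\big(b_1+x_{m+1}(1),\dots,b_k+x_{m+k}(1)\big)\in M.\]
As $m\to\infty$, the tuple $(x_{m+i}(1))_i$ is asymptotically free from any fixed finite subset of $M$. So $\|z_m-E_M(u)\|_2\to\|z-E_M(u)\|_2$, and for all large $m$ we have
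\begin{equation}\label{zm}
\|z_m-E_M(u)\|_2\leq d(u)+2\eps.
\end{equation}

Now take $T<1$ close to $1$. Since $\eta_i^T\to\eta_i^1$ as $T\to1$, there are orthonormal vectors $\zeta_i\in\cK_T$ close to the $\eta_i^T$. With $P^0$ as in Lemma \ref{innov}, we have
\[P_{n,T}=P^0*\{x(\zeta)\mid\zeta\in\cK_T\}''.\]
The processes $y_i$ of that lemma span an infinite dimensional semicircular space, which is free from $P^0$. Hence there is an embedding $\pi:P_{n,T}\to P_{m+k,T}$ that is the identity on $P^0$ and sends $x(\zeta_i)$ to $T^{-1/2}y_i(T)$. The elements
\[\pi(x(\eta_i))=x(\eta_i-\eta_i^T)+\pi(x(\eta_i^T))\]
have norm $2\|\eta_i\|$. By choosing first $T$ and then $m$, we can make them as close as we like in $\|\cdot\|_2$ to $b_i+x_{m+i}(1)$, with $m$ so large that \eqref{zm} holds. In particular, we can arrange that $\|\pi(z)-z_m\|_2\leq\eps$. As $\pi$ fixes $Q$, the unitary $u'=\pi(u)$ belongs to $\mathcal X$, and $\|u'-z_m\|_2\leq2\eps$. Together with \eqref{zm}, this proves the claim.

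Applying the claim repeatedly, with $\eps=2^{-l}$ at step $l$, we get a $\|\cdot\|_2$-Cauchy sequence $u_l\in\mathcal X$ with $d(u_l)\to0$. Its limit is a Haar unitary that lies in $M$ and is free from $Q$.
\end{proof}

\begin{rem}\label{final}
$1^\circ$ The MASAs $A_\alpha$ come from groups. Put $\Gamma_n=\prod_{j\leq n}K_j\times Z_j$. Then $M_{>0}$ is the von Neumann algebra of the fundamental group of a ray of finite groups, with vertex groups $\Gamma_{n-1}\times H_n$ and edge groups $\Gamma_n\times W_n$. The subgroup $\bigcup_n\Gamma_n$, which generates $A_\alpha$, is the stabilizer of an end of the Bass--Serre tree. Stabilizers of boundary points were used as a source of maximal amenable subalgebras by Boutonnet and Carderi \cite{BoCa15}. Theorem \ref{main} may also be compared with Ornstein's example of a factor of a Bernoulli shift that is maximal for its entropy and yet has no independent complement \cite{Or75}.

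$2^\circ$ For a general free product $M$ of diffuse algebras, part of Theorem \ref{main} can be obtained without \cite{GW26}. Write $M$ as a free product of two diffuse algebras, choose a semicircular element $s_i$ in each, and construct the $A_\alpha$ inside $\{s_1,s_2\}''=L\F_2$. The corners of $\{s_i\}''\subset L\F_2$ have $\gamma=1$, so $A_\alpha\nprec_{L\F_2}\{s_i\}''$ by Lemma \ref{gamma}. The lifting argument in the proof of \cite[Theorem 1.1]{BP23} then shows that the $A_\alpha$ are maximal amenable and pairwise non-intertwinable in $M$. They are not freely complemented in $M$, by the proof of Theorem \ref{alltypes}.

$3^\circ$ The condition $\gamma=1$ does not imply free complementation. If one takes $d_n=c_0r_{n+1}$, with $c_0$ a large integer, and equality in \eqref{Qn}, then $\log\dim Q_n=O(n\log n)$. The upper bound in Lemma \ref{gamma} gives $\gamma=1$ for the resulting maximal amenable MASA, while the proof of Theorem \ref{alltypes} still applies to it. We do not know an intrinsic characterization of the freely complemented MASAs of $L\F_n$.
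\end{rem}

\end{document}
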